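\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[The variance of the nodal count]{On the Variance of the Nodal Count of Random Spherical Eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of nodal domains of a Gaussian spherical eigenfunction of degree $\ell$ has variance $O(\ell^{2+\eps})$ for every $\eps>0$. This is the upper bound predicted by the percolation model of Bogomolny and Schmit. At an arbitrary level, the number of level curves equals an affine function of the polyspectra of orders two and three, up to an error $O(\ell^{1+\eps})$ in $L^2$. The main step is a percolation estimate that needs neither positive association nor finite energy: the number of level curves crossing a square of $r$ wavelengths is $O(\ell^{\eps}\sqrt r)$ in $L^2$.

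\begin{itemize}
\item \textbf{Keywords and Phrases:} Random Spherical Harmonics, Nodal Domains, Bogomolny--Schmit Conjecture, Percolation, Wiener Chaos
\item \textbf{AMS Classification:} 60G60; 60K35, 58J50, 33C55
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}

The high energy fluctuations of \emph{local} functionals of a Gaussian spherical eigenfunction $f_\ell$ are by now well understood. Marinucci and Wigman \cite{MW} proved central limit theorems for the polyspectra and for the Defect, by expanding in Wiener chaos and estimating integrals of products of Legendre polynomials. The variance and the limit law of the nodal length are also known \cite{Wig,MRW}. All these quantities are integrals over the sphere of a function of $f_\ell$ and its derivatives.

The statistic behind much of the interest in the model has no such representation. Following Berry \cite{Berry}, random waves are expected to describe the eigenfunctions of chaotic systems, and Blum, Gnutzmann and Smilansky \cite{BGS} proposed the number of nodal domains as a test of quantum chaos. Bogomolny and Schmit \cite{BS} argued that nodal domains behave like clusters of critical percolation. They predicted that both the mean and the variance of their number $\mathcal N_\ell$ grow like the eigenvalue. For the mean this was proved by Nazarov and Sodin \cite{NS1}. For the variance, the prediction is formulated in \cite{NS2} as
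\begin{equation}\label{eq:BS}
\ell^{2-\eps}<\Var(\mathcal N_\ell)<\ell^{2+\eps}
\end{equation}
for every $\eps>0$ and large $\ell$.

The published bounds are far from \eqref{eq:BS}. Nazarov and Sodin \cite{NS1,NS2} showed that $\ell^{\sigma}\ll\Var(\mathcal N_\ell)\ll\ell^{4-2/15}$ for some $\sigma>0$. For the planar random wave in a square of side $\ell$, the upper exponent was lowered to $4-1/8$ by Priya \cite{Priya} and to $7/2$ by Beliaev, McAuley and Muirhead \cite{BMM3}. At many non-zero levels the planar variance is at least of order $\ell^3$ \cite{BMM1}. Sharp asymptotics are available for fields with integrable covariance \cite{BMM2,BMM3,Mc} and, through a chaos expansion, for the discrete Gaussian free field \cite{MM}. These results do not cover eigenfunctions, whose correlations oscillate and decay only like the inverse square root of the distance. In this paper we prove the upper bound in \eqref{eq:BS}.

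\subsection{Statement of the main results}

Let $\cH$ be the space of real spherical harmonics of degree $\ell$, with the norm $\|h\|^2=\frac{2\ell+1}{4\pi}\int_{\mathbb S^2}h^2$. Let $f=f_\ell$ be the standard Gaussian vector in $\cH$. Its covariance is
\[
K(x,y)=\E[f(x)f(y)]=P_\ell(\langle x,y\rangle),
\]
where $P_\ell$ is the Legendre polynomial. We write $\mathcal N_\ell$ for the number of connected components of $\{f_\ell\neq0\}$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a constant $C_\eps$ such that, for all $\ell\ge1$,
\[
\Var(\mathcal N_\ell)\le C_\eps\,\ell^{2+\eps}.
\]
\end{theorem}

This is a consequence of a reduction principle that holds at every level. Let $N_\ell(u)$ be the number of components of $\{f_\ell=u\}$, so that $\mathcal N_\ell=N_\ell(0)+1$ almost surely. Let $h_{\ell;q}=\int_{\mathbb S^2}H_q(f_\ell)$ be the polyspectra of \cite{MW}, where $H_q$ is the Hermite polynomial.

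\begin{theorem}\label{thm:reduction}
For every $u\in\R$ there are real numbers $\alpha_\ell(u),\beta_\ell(u)$, which vanish when $u=0$, such that for every $\eps>0$
\[
\Var\big(N_\ell(u)-\alpha_\ell(u)h_{\ell;2}-\beta_\ell(u)h_{\ell;3}\big)=O_{u,\eps}(\ell^{2+\eps}).
\]
\end{theorem}

The vanishing of $\alpha_\ell(0)$ is an elementary instance of Berry's cancellation; see \cite{GMPPS} for general results of this kind. The content of Theorem \ref{thm:reduction} is the bound on the remainder, and the obstacle is the contribution of long level curves.

From now on we measure distances by $d(x,y)=\ell\arccos\langle x,y\rangle$, so that the wavelength is of order one. Caps $B(x,s)$, diameters, lengths, areas and derivatives all refer to this metric. The north pole is denoted by $o$.

\begin{theorem}\label{thm:long}
Let $M_r$ be the number of components of $\{f_\ell=u\}$ that meet $B(o,r)$ and have diameter at least $r$. For every $\eps>0$, uniformly in $1\le r\le\pi\ell$,
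\[
\E[M_r^2]=O_{u,\eps}(\ell^{\eps}r).
\]
\end{theorem}

Comparing lengths gives only $\E[M_r^2]=O(r^2)$. In particular, Theorem \ref{thm:long} shows that the expected number of macroscopic nodal lines is $O(\ell^{1/2+\eps})$. The percolation model predicts that $M_r$ is of order one. We do not prove this, and we do not address the lower bound in \eqref{eq:BS} or the limit law of $\mathcal N_\ell$.

\subsection{On the proofs of the main results and outline of the paper}

In Section \ref{sec:variance} we show that the curves of diameter about $r$ contribute $O(\ell^2r^{-1}\E[M_{r/2}^2]\log\ell)$ to the variance in the chaoses of order four and higher. Thus the exponent in Theorem \ref{thm:long} is exactly the one that Theorem \ref{thm:main} requires.

Theorem \ref{thm:long} is proved in Section \ref{sec:cross}. Suppose that, with a probability that is not too small, a square of side $r$ is crossed horizontally by $m$ distinct components of $\{f>u\}$. By symmetry the same holds vertically. By Gaussian isoperimetry we can pass from the first picture to the second by adding a harmonic of norm about one, whose typical size in the square is $\delta=r^{-1/2}$. Such a change must cut each of the $m$ components about $m$ times. In Section \ref{sec:core} we show that lowering the field by $\delta$ produces only about $\delta^2r^2=r$ cuts of this kind. Hence $m^2$ is at most about $r$.

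For independent percolation, the bound on the number of cuts is a second order form of the argument of Aizenman, Kesten and Newman \cite{AKN,GGR}. That argument needs independent local randomness, which an analytic field does not have. We add such randomness artificially, and we show that it changes the relevant expectation by only a small fraction of the quantity that we are estimating, taken at a larger value of $\delta$. An induction on $\delta$ then concludes.

Several ingredients have precedents. The use of isoperimetry for nodal counts goes back to \cite{NS1}. The near independence of well separated saddles is the basis of \cite{NS2}, where it is used at a single scale. A multi-scale four-arm bound for independent percolation is due to Garban \cite[Appendix B]{SS}, and our use of a ghost field is inspired by Hutchcroft \cite{Hu}. The coupling in Section \ref{sec:squares} is a discrete version of F\"ollmer's drift \cite{Fo}, and Lemma \ref{lem:arc} is in the spirit of \cite{AB}. Standard estimates for spherical harmonics are collected in the Appendix.

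\subsubsection{Some conventions}

We fix $u\in\R$ and a small $\eta\in(0,1/100)$, assume that $\ell$ is large, and put $L=\log\ell$. Constants may depend on $u$, $\eta$ and $\eps$ only. We write $X\ll Y$ or $X=O(Y)$ for a bound by $CY$, and $X\lesssim Y$ for $X\le L^CY$. A quantity is \emph{negligible} if it is $O(\ell^{-p})$ for every $p$. The norm in $L^2(\PP)$ is $\|\cdot\|_2$.

\section{The effect of lowering the field}\label{sec:core}

\subsection{Some preliminaries}\label{sec:prelim}

Let $1\le r\le\ell/100$. We identify $\square_r=[-r,r]^2$ with its image under the gnomonic chart $x\mapsto(x,\ell)/|(x,\ell)|$. Its sides are arcs of great circles, its quarter turn is an isometry, and $d(x,y)\le|x-y|\le2d(x,y)$ on it.

It is convenient to work with piecewise polynomials. Tile $\square_r$ by closed squares, called \emph{cells}, of side $\rho\in[\ell^{-2\eta},2\ell^{-2\eta}]$. A \emph{face} of a cell is the cell itself, one of its sides or one of its corners. Put $D=\lceil30/\eta\rceil$, and let $I\subset\square_r$ be the grid of mesh $\rho/D$ through the corners. Then $|I|\le\ell^3$.

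For $i\in I$ let $T_i$ be the union of the (at most four) cells containing $i$. Let $e_i$ be the continuous function that equals, on each of these cells, the tensor Bernstein polynomial of bidegree $(D,D)$ with control point $i$, and vanishes on all other cells. Then $e_i\ge0$ and $\sum_ie_i=1$. We identify $G\in\R^I$ with the function $\sum_iG_ie_i$. Inequalities between vectors are meant coordinatewise, and $w_E$ denotes $w$ with the coordinates outside $E\subset I$ set to zero.

Let $\cS h\in\R^I$ be the interpolant of a function $h$ at the points of $I$. Each coordinate $(\cS h)_i$ is a linear combination of values of $h$ in $T_i$, with bounded weights that sum to one. Also $\|\cS h-h\|_\infty\ll\rho^{D+1}\|h\|_{C^{D+1}}$. By Lemma \ref{lem:A1}, outside an event of negligible probability,
\begin{equation}\label{eq:interp}
\|\cS f-f\|_\infty<\ell^{-50}.
\end{equation}

A \emph{cluster} of $G$ is a component of $\{x\in\square_r:G(x)>0\}$. Fix a union of cells $Z$, possibly empty, and let $k(G)$ be the number of clusters of $G$ that do not meet $Z$. Equivalently, $k(G)$ is the dimension of the space $\cL(G)$ of locally constant functions on $\{G>0\}$ that vanish at the points of $Z$. Put
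\[
\Delta(G;v,w)=k(G+v+w)-k(G+v)-k(G+w)+k(G).
\]
This is additive in each increment, in the sense that
\[
\Delta(G;v+v',w)=\Delta(G;v,w)+\Delta(G+v;v',w).
\]

A \emph{profile} is a vector $a\in(0,\infty)^I$ such that
\begin{equation}\label{eq:profile}
a_i\le a_j\,(1+|i-j|)^{1/2-\eta}\qquad\text{for all }i,j\in I.
\end{equation}
Given $F\in\R^I$, a profile $a$ and $\lambda>0$, consider the box
\[
\cB_\lambda=\{G\in\R^I:F-\lambda a\le G\le F+\lambda a\}.
\]
Choose a constant $C_1$ such that $|G-F|+\rho|\nabla(G-F)|\le C_1\lambda a_i$ on each cell of $T_i$, for all $i$ and all $G\in\cB_\lambda$. Let $\cA_\lambda$ be the set of $i\in I$ for which some face $\Sigma$ of a cell of $T_i$ contains a point $x$ with
\begin{equation}\label{eq:sens}
|F(x)|+\rho|\nabla_\Sigma F(x)|\le C_1\lambda a_i .
\end{equation}
Here $\nabla_\Sigma$ is the gradient along $\Sigma$, which is zero at a corner.

\begin{lemma}\label{lem:top}
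\begin{enumerate}[(a)]
\item There is a constant $C_0$ such that, for every $G$, every cell $Q$ and every $i$, the sets $\{G>0\}\cap Q$ and $\{G>0\}\cap\{e_i>0\}$ have at most $C_0$ components. Changing one coordinate of $G$ changes $k(G)$ by $O(1)$.
\item Let $i\notin\cA_\lambda$, $t>0$ and $G,G+te_i\in\cB_\lambda$. Then inclusion is a bijection between the clusters of $G$ and those of $G+te_i$, and corresponding clusters meet the same cells. Hence on $\cB_\lambda$ the function $k$ depends only on the coordinates in $\cA_\lambda$.
\item Let $v,w\ge0$ be such that the product of the functions $v$ and $w$ vanishes. Then $\Delta(G;v,w)$ is the dimension of the cokernel of the map
\[
\cL(G+v)\oplus\cL(G+w)\to\cL(G),\qquad(\alpha,\beta)\mapsto\alpha-\beta .
\]
In particular $\Delta(G;v,w)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) These are semi-algebraic sets of bounded complexity, so they have a bounded number of components \cite{BCR}. Changing $G_i$ affects only the $O(1)$ clusters whose closure meets $T_i$.

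(b) For $0\le s\le t$, zero is a regular value of $G+se_i$ on every face of every cell of $T_i$. In such a cell the zero set is therefore a smooth curve, transversal to the sides and avoiding the corners, which moves by an isotopy. Nothing changes in the other cells. So the components of the positivity set in all the faces, and the inclusions among them, do not change with $s$. These data determine the clusters and the cells they meet.

(c) The open sets $\{G+v>0\}$ and $\{G+w>0\}$ have intersection $\{G>0\}$ and union $\{G+v+w>0\}$. The kernel of the map is thus isomorphic to $\cL(G+v+w)$, and we count dimensions.
\end{proof}

\subsection{The core}

Set
\[
\rho'=L\rho,\qquad R=\ell^\eta,\qquad\theta=R^{-\eta}=\ell^{-\eta^2},\qquad\kappa=\theta^{-1/3}.
\]
Two indices $i\ne j$ \emph{interact} in $\cB_\lambda$ if $\Delta(G;se_i,te_j)\ne0$ for some rectangle whose four vertices lie in $\cB_\lambda$. This defines a graph on $I$. The \emph{core} $\cC_\lambda$ is the union of the components of this graph whose Euclidean diameter exceeds $\rho'$. It increases with $\lambda$, and $\cC_\lambda\subset\cA_\lambda$ by Lemma \ref{lem:top}(b). Informally, $\cA_\lambda$ marks the saddles whose sign can change within the box, and $\cC_\lambda$ marks those whose effect on $k$ depends on the sign of another saddle.

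For the rest of this section we take
\begin{equation}\label{eq:setting}
F=\phi+\sigma\cS g,\qquad A=1+\sigma^{-2}\sum_{i\in I}a_i^2 .
\end{equation}
Here $g$ is a copy of $f_\ell$, while $\phi\in\R^I$, $\sigma>0$ and the profile $a$ are deterministic and arbitrary.

\begin{proposition}\label{prop:core}
Uniformly in $r,\phi,\sigma,a$ and $Z$, we have $\E|\cC_1|\lesssim\ell^{10\eta}A$.
\end{proposition}

The point is that the bound is quadratic in $a$, whereas the size of $\cA_1$ is in general linear in $a$.

\subsection{Proof of Proposition \ref{prop:core}}

\subsubsection{On the proof}

Write $n(\lambda)=\E|\cC_\lambda|$. We shall prove that for all $\lambda\ge1$
\begin{equation}\label{eq:rec}
n(\lambda)\lesssim\kappa^{-2}n(L\kappa\lambda)+\ell^{10\eta}\lambda^2A .
\end{equation}
By Lemma \ref{lem:top}(c), the size of the core is controlled by a second difference, in the direction $a$, of the long range part of $k$. Shifting $F$ on one small block has nearly the same effect on this part as adding a multiple of the covariance kernel, and the latter hardly changes the law of $F$. We may therefore add independent noise to all the blocks, one at a time. Once the noise is present, the second difference can be bounded cluster by cluster.

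\subsubsection{Crowded indices}

Call $i\in\cA_\lambda$ \emph{crowded} if there is $j\in\cA_\lambda$ with $\rho'/2<|i-j|\le2R$.

\begin{lemma}\label{lem:crowded}
For $\lambda\ge1$, the expected number of crowded indices in $\cA_\lambda$ is $O(\ell^{9\eta}\lambda^2A)$.
\end{lemma}

\begin{proof}
We use Yomdin's quantitative Sard theorem \cite{Yo,YC}. It states that for a polynomial $p$ on the unit cube and $\gamma>0$, the set $\{p(x):|\nabla p(x)|\le\gamma\}$ is covered by a number of intervals of length $\gamma$ that depends only on the degree and the dimension.

Fix $i,j$ with $|i-j|>\rho'/2$, and put $\delta=\lambda\max(a_i,a_j)+\sigma\ell^{-10}$. By Gaussian regression $g=g'+sh_1+th_2$, where $(s,t)=(g(i),g(j))$ is independent of $g'$. Here $h_1(i)=h_2(j)=1$, $h_1(j)=h_2(i)=0$, and
\[
\|h_1\|=\|h_2\|=(1-K(i,j)^2)^{-1/2}\ll1/\rho'
\]
by Lemma \ref{lem:A1}. The density of $(s,t)$ is also $O(1/\rho')$. Since $\rho/\rho'=1/L$, the coordinates of $\cS h_1$ and $\cS h_2$ in $T_i$ are $1+O(1/L)$ and $O(1/L)$ respectively. In $T_j$ the roles are reversed.

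Fix $g'$, and let $E$ be the set of $(s,t)$ for which $i,j\in\cA_\lambda$. Consider a square in the $(s,t)$-plane with centre $(s_0,t_0)$ and side $b\ge L\delta/\sigma$, and let $F^0$ be the field at its centre. If $(s,t)\in E$ lies in this square, then \eqref{eq:sens} gives a point $x$ in one of $O(1)$ faces $\Sigma$ with
\[
|F^0(x)+\sigma(s-s_0)|+\rho|\nabla_\Sigma F^0(x)|\ll\sigma b/L .
\]
By Yomdin's theorem, $s$ lies in a union of $O(1)$ intervals of length $b/L$. The same holds for $t$. So the part of $E$ in our square is covered by $O(1)$ squares of side $b/L$.

Start from $[-L,L]^2$ and repeat this until the side drops below $L\delta/\sigma$. That takes $O(L/\log L)$ steps, so $E\cap[-L,L]^2$ has area at most $\ell^{o(1)}\delta^2/\sigma^2$. Up to a negligible term,
\[
\PP(i,j\in\cA_\lambda)\le\ell^{2\eta+o(1)}\delta^2/\sigma^2 .
\]
Each index has $O(\ell^{6\eta})$ others within distance $2R$. Summing over the pairs proves the lemma.
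\end{proof}

\subsubsection{Short range and long range terms}

Fix $\lambda\ge1$ and put $\xi=\kappa\lambda$. Until the end of the proof of \eqref{eq:rec}, the symbols $\cB,\cA,\cC$ without a subscript refer to the parameter $L\xi$. Every vector at which we evaluate $k$ differs from $F$ by $O(\xi a)$, and so lies in $\cB$.

Order $I$ arbitrarily, and let $P_i=\{j<i:|i-j|\le\rho'\}$. For $G,w\in\R^I$ define
\begin{align*}
\delta_i(G,w)&=k(G+w_{P_i\cup\{i\}})-k(G+w_{P_i}),\\
\Phi_G(w)&=k(G+w)-k(G)-\sum_{i\in I}\delta_i(G,w).
\end{align*}
By Lemma \ref{lem:top}(a), changing one coordinate of $w$ changes $\Phi_G(w)$ by $O(L^2)$. In particular $|\Phi_G(w)|\le\ell^4$ always.

On $\cB$ we can write $k=\sum_ck_c$, where $c$ runs over the components of the interaction graph and $k_c$ depends only on the coordinates in $c$. The expression $\Phi_G(w)$ is linear in $k$. If $\diam c\le\rho'$, the contribution of $k_c$ telescopes to zero. Therefore
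\begin{equation}\label{eq:onlycore}
\Phi_G(w)=\Phi_G(w_{\cC})\qquad\text{whenever }G,\,G+w\in\cB .
\end{equation}

Partition $I$ into \emph{blocks} $\Lambda$ by a square grid of mesh $\ell^{-\eta}$. By averaging over translations, we can choose a deterministic grid such that the expected number of points of $\cC$ within distance $\rho'$ of its lines is $O(\rho'\ell^{\eta}n(L\xi))$. This is at most $\kappa^{-2}n(L\xi)$. Put $n_\Lambda=|\cC\cap\Lambda|$. A block is \emph{good} if the following hold, and \emph{bad} otherwise:
\begin{itemize}
\item $n_\Lambda\ge1$;
\item $\xi a_i\le\theta\sigma$ for all $i\in\Lambda$;
\item the set $c(\Lambda)$ of points of $\cA$ within distance $R$ of $\Lambda$ is contained in $\Lambda$ and has diameter at most $\rho'$.
\end{itemize}
Define
\[
\err_\Lambda=L^4\big(\kappa^{-2}\E[n_\Lambda]+\E[n_\Lambda;\,\Lambda\text{ bad}]\big)+\ell^{-10},\qquad\Err=\sum_\Lambda\err_\Lambda .
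\]
A point $i\in\cC$ in a bad block is crowded in $\cA$, or lies within $\rho'$ of a grid line, or satisfies $2\xi a_i>\theta\sigma$. There are at most $4\theta^{-2}\xi^2A$ indices of the last kind. By Lemma \ref{lem:crowded},
\begin{equation}\label{eq:Err}
\Err\lesssim\kappa^{-2}n(L\xi)+\ell^{10\eta}\lambda^2A .
\end{equation}

Suppose that $\Lambda$ is good, that $v$ is supported in $\Lambda$ and that $w$ is supported outside $\Lambda$. The terms $\delta_i$ with $i\notin\cA$ vanish, and those with $i\in\cA\setminus c(\Lambda)$ do not involve $v$. For $i\in c(\Lambda)$ we have $\delta_i(G,w)=0$, while the terms $\delta_i(G,w+v)$ add up to $k(G+v)-k(G)$. Hence
\begin{equation}\label{eq:good}
\Phi_G(w+v)-\Phi_G(w)=\Delta(G;v,w).
\end{equation}
On the right we may replace $v$ and $w$ by their restrictions to $c(\Lambda)$ and $\cA\setminus c(\Lambda)$. These sets are far apart, so $\Delta(G;v,w)\ge0$ if $v,w\ge0$, by Lemma \ref{lem:top}(c).

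\subsubsection{Shifting one block}

Let $\tau$ be uniform on $[-\lambda,\lambda]$ and independent of $g$. Put $F'=F+\tau a$ and $\Phi=\Phi_{F'}$. Define
\[
\partial_\Lambda(w;s,t)=\Phi\big(w_{\Lambda^c}+(s+t)a_\Lambda\big)-\Phi\big(w_{\Lambda^c}+sa_\Lambda\big).
\]
By \eqref{eq:onlycore} this is $O(L^2n_\Lambda)$. If $\Lambda$ is good, then \eqref{eq:good} and additivity give
\begin{equation}\label{eq:partial}
\partial_\Lambda(w;s,t)=\Delta(F'+sa_\Lambda;\,ta_\Lambda,\,w_{\Lambda^c}).
\end{equation}

\begin{lemma}\label{lem:block}
Let $s,t\in[-2\xi,2\xi]$, and let $w,w'$ be deterministic vectors between $-2\xi a$ and $2\xi a$. Then:
\begin{enumerate}[(i)]
\item $|\E\,\partial_\Lambda(w;s,t)-\E\,\partial_\Lambda(w;0,t)|\le\err_\Lambda$;
\item if $t\ge0$ and $w\le w'$, then $\E\,\partial_\Lambda(w;s,t)\le\E\,\partial_\Lambda(w';s,t)+\err_\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
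When $\Lambda$ is good and $t\ge0$, the quantity \eqref{eq:partial} is non-decreasing in $w$. This gives (ii). For (i) we may assume that $\xi a_i\le\theta\sigma$ on $\Lambda$, since otherwise $\Lambda$ is always bad. Consider the deterministic function
\[
\psi(G)=\Phi_G(w_{\Lambda^c}+ta_\Lambda)-\Phi_G(w_{\Lambda^c}).
\]
Then $\psi(F')=\partial_\Lambda(w;0,t)$, and $\psi(G)=O(L^2n_\Lambda)$ whenever $G-F=O(\xi a)$.

Fix $x\in\Lambda$, and put $h=\sigma^{-1}sa_xK(x,\cdot)\in\cH$ and $p=\sigma\cS h$. Then $\|h\|\le2\theta$. By Lemma \ref{lem:A1} and \eqref{eq:profile},
\[
|p_i|\ll\xi a_x(1+|i-x|)^{-1/2}\le\xi a_i(1+|i-x|)^{-\eta}
\]
for all $i$. Moreover $p_i=sa_i(1+O(\ell^{-\eta}))$ for $i\in\Lambda$. Thus $p=O(\xi a)$, and if $\Lambda$ is good then
\begin{equation}\label{eq:close}
|(p-sa_\Lambda)_i|\le C\theta\xi a_i\qquad\text{for all }i\in\cA .
\end{equation}

The Cameron--Martin formula gives
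\[
\E\,\psi(F'+p)-\E\,\psi(F')=\E\Big[\psi(F')\big(e^{\langle g,h\rangle-\|h\|^2/2}-1\big)\Big].
\]
The event $|\langle g,h\rangle|>\theta L$ makes a negligible contribution, and its complement contributes $O(\theta L^3\E[n_\Lambda])$.

It remains to compare $\psi(F'+p)$ with $\partial_\Lambda(w;s,t)$. If $\Lambda$ is bad, both are $O(L^2n_\Lambda)$. Now fix $g$ such that $\Lambda$ is good. Write $c=c(\Lambda)$ and $G^0=F-L\xi a$, and for $G\in\cB$ set
\[
M(G)=\Delta\big(G^0;\,(G-G^0)_c,\,(G-G^0)_{\cA\setminus c}\big).
\]
By Lemma \ref{lem:top}, the function $M$ is non-decreasing in every coordinate, and $0\le M\ll|c|\ll L^2$. The difference $k-M$ is the sum of a function of the coordinates in $\Lambda$ and a function of those outside $\Lambda$. So we may replace $k$ by $M$ on the right of \eqref{eq:good} and \eqref{eq:partial}.

It follows that $\psi(F'+p)-\partial_\Lambda(w;s,t)$ is a signed sum of four terms
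\[
M(G+\tau a+p-sa_\Lambda)-M(G+\tau a),
\]
with $G$ independent of $\tau$. By \eqref{eq:close} and monotonicity, each term is bounded in absolute value by
\[
M\big(G+(\tau+C\theta\xi)a\big)-M\big(G+(\tau-C\theta\xi)a\big).
\]
The average of this over $\tau$ is $O(L^2\theta\xi/\lambda)=O(L^2\kappa^{-2})$. Since $\PP(\Lambda\text{ good})\le\E[n_\Lambda]$, part (i) follows.
\end{proof}

\subsubsection{Bounding the core by a second difference}

Put $\mu=2\lambda$ and
\[
\mathcal D=\E\big[\Phi(3\mu a)-\Phi(\mu a)-\Phi(-\mu a)+\Phi(-3\mu a)\big].
\]

\begin{lemma}\label{lem:lower}
We have $n(\lambda)\ll L^2(\mathcal D+7\,\Err)$.
\end{lemma}

\begin{proof}
Let $X_\Lambda=\partial_\Lambda(\mu a;-\mu,2\mu)-\partial_\Lambda(-\mu a;-\mu,2\mu)$. If $\Lambda$ is good, then
\[
X_\Lambda=\Delta(F'-\mu a;\,2\mu a_\Lambda,\,2\mu a_{\Lambda^c})\ge0 .
\]
If in addition $\Lambda$ meets $\cC_\lambda$, then some index of $c(\Lambda)$ interacts in $\cB_\lambda$ with some index of $\cA\setminus c(\Lambda)$, because $\diam c(\Lambda)\le\rho'$. The box $\cB_\lambda$ lies between $F'-\mu a$ and $F'+\mu a$. Additivity and non-negativity of $\Delta$ then give $X_\Lambda\ge1$. A good block contains $O(L^2)$ points of $\cC_\lambda$, so
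\[
\E|\cC_\lambda\cap\Lambda|\ll L^2(\E X_\Lambda+\err_\Lambda).
\]
Raising the blocks one at a time, we can write
\begin{align*}
\Phi(3\mu a)-\Phi(\mu a)&=\sum_\Lambda\partial_\Lambda(w^\Lambda;\mu,2\mu),\\
\Phi(-\mu a)-\Phi(-3\mu a)&=\sum_\Lambda\partial_\Lambda(\bar w^\Lambda;-3\mu,2\mu),
\end{align*}
with deterministic $w^\Lambda\ge\mu a$ and $\bar w^\Lambda\le-\mu a$. Lemma \ref{lem:block} now gives $\sum_\Lambda\E X_\Lambda\le\mathcal D+6\,\Err$.
\end{proof}

\subsubsection{Bounding the second difference}

\begin{lemma}\label{lem:upper}
We have $\mathcal D\lesssim\kappa^{-2}n(L\xi)+\Err+1$.
\end{lemma}

\begin{proof}
Let $Y=(Y_\Lambda)$ be independent standard Gaussian variables, independent of $(g,\tau)$. Let $\varsigma=\xi/L$, and let $\chi$ be the truncation of a real number to $[-2\xi,2\xi]$. For $y=(y_\Lambda)$ put $w(y)=\sum_\Lambda\chi(y_\Lambda)a_\Lambda$. Define
\[
\varphi(t)=\E_Y\,\Phi\big(w(t+\varsigma Y)\big),
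\]
where $t$ is added to every coordinate and only $Y$ is averaged.

We first show that the noise has little effect:
\begin{equation}\label{eq:swap}
|\E\,\varphi(t)-\E\,\Phi(ta)|\le\Err+1\qquad(|t|\le3\mu).
\end{equation}
Condition on the numbers $z_\Lambda=\varsigma|Y_\Lambda|$. At a negligible cost we may assume that they are all at most $\xi$, so that no truncation occurs. Switch on the noise one block at a time. Given the other signs, the step at $\Lambda$ changes the expectation by
\[
\tfrac12\big(\E\,\partial_\Lambda(w;t,z_\Lambda)-\E\,\partial_\Lambda(w;t-z_\Lambda,z_\Lambda)\big)
\]
for some deterministic $w$. By Lemma \ref{lem:block}(i) this is at most $\err_\Lambda$ in absolute value, which proves \eqref{eq:swap}.

Next we fix $(g,\tau)$ and show that
\begin{equation}\label{eq:second}
\varphi''(t)\lesssim\xi^{-2}|\cC|\qquad\text{for all }t .
\end{equation}
By \eqref{eq:onlycore} we may replace $w(y)$ by $w(y)_\cC$. Then only the terms $\delta_i$ with $i\in\cC$ remain. Each is $O(1)$ and depends on at most four of the $y_\Lambda$, so together they contribute $O(\varsigma^{-2}|\cC|)$ to $\varphi''$.

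To treat the main term, let $T_\Lambda=\bigcup_{i\in\cC\cap\Lambda}T_i$. For a set $S$ of blocks, let $N_S(y)$ be the number of clusters of $F'+w(y)_\cC$ that avoid $Z$ and whose closure meets $T_\Lambda$ exactly for $\Lambda\in S$. Changing the $y_\Lambda$ with $\Lambda\notin S$ does not change the field on the closure of such a cluster. So $N_S$ depends only on $(y_\Lambda)_{\Lambda\in S}$. Moreover, for every $y$,
\[
k(F'+w(y)_\cC)=\sum_SN_S(y),\qquad\sum_{S\ne\emptyset}N_S(y)\ll|\cC| .
\]
For $S\neq\emptyset$ put $Y_S=|S|^{-1/2}\sum_{\Lambda\in S}Y_\Lambda$. Differentiating the Gaussian density gives
\[
\frac{d^2}{dt^2}\E_YN_S(t+\varsigma Y)=\varsigma^{-2}|S|\,\E_Y\big[N_S(t+\varsigma Y)(Y_S^2-1)\big].
\]
Each $T_\Lambda$ meets the closures of $O(n_\Lambda)$ clusters, so $\sum_S|S|N_S\ll|\cC|$. Hence the terms with $|Y_S|\le L$ contribute at most $O(\varsigma^{-2}L^2|\cC|)$. For the other terms, note that for each $j\ge1$
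\[
\sum_{|S|=j}\E_Y\big[N_S(t+\varsigma Y)e^{\pm LY_S-L^2/2}\big]=\sum_{|S|=j}\E_YN_S\big(t\pm\varsigma Lj^{-1/2}+\varsigma Y\big)\ll|\cC| .
\]
Also $x^2\le L^2e^{-L^2/2}\,e^{L|x|-L^2/2}$ for $|x|\ge L$. Since $j\le\ell^3$, these terms contribute a negligible multiple of $\varsigma^{-2}|\cC|$. This proves \eqref{eq:second}.

Finally, $\varphi(3\mu)-\varphi(\mu)-\varphi(-\mu)+\varphi(-3\mu)\le8\mu^2\sup\varphi''\lesssim\kappa^{-2}|\cC|$. Take expectations and use \eqref{eq:swap}.
\end{proof}

\subsubsection{Concluding the proof of Proposition \ref{prop:core}}

Lemmas \ref{lem:lower} and \ref{lem:upper}, together with \eqref{eq:Err}, give \eqref{eq:rec}. In terms of $\omega(\lambda)=n(\lambda)/(\lambda^2A)$ it reads
\[
\omega(\lambda)\lesssim\omega(L\kappa\lambda)+\ell^{10\eta}.
\]
For $\lambda\ge\ell^2$ we have $\omega(\lambda)\le1$, since $|I|\le\ell^3$. Starting from $\lambda=1$ we reach this range in at most $\lceil6/\eta^2\rceil$ steps, each of which loses a fixed power of $L$. Hence $\omega(1)\lesssim\ell^{10\eta}$. \qed

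\subsection{Chains}

Let $G\in\R^I$ and $W\subset\square_r$. A \emph{$G$-chain in $W$} of length $n$ is a sequence of cells $Q_0,\dots,Q_n$ in which any two consecutive cells either touch, or both meet a common cluster of $G$ that is contained in $W$. For a cluster $W$ of $F$, let $\mathfrak d(W)$ be the least $n$ such that any two cells meeting $W$ are joined by an $(F-a)$-chain in $W$ of length at most $n$. This measures how often a path in $W$ must be cut when the field is lowered by $a$. Put
\[
\mathcal X(F,a)=\sum_{W}\big(\mathfrak d(W)-L^4\big)_+ ,
\]
where the sum is over the clusters of $F$.

\begin{proposition}\label{prop:chain}
In the setting \eqref{eq:setting}, we have $\E\,\mathcal X(F,a)\lesssim\ell^{10\eta}A$.
\end{proposition}

\begin{proof}
In this proof $\cA=\cA_1$. Let $G=F-a$ and $G^+=G+a_\cA$. By Lemma \ref{lem:top}(b), each cluster $W$ of $F$ contains exactly one cluster $W^+$ of $G^+$, and the two meet the same cells. The set $W^+$ is covered by relatively open connected sets of two kinds:
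\begin{itemize}
\item \emph{islands}, which are the clusters of $G$ in $W^+$;
\item \emph{joints}, which are the components of $W^+\cap\{e_i>0\}$ for $i\in\cA$. We call $i$ the label of such a joint.
\end{itemize}
Each label is carried by at most $C_0$ joints, counting over all $W$.

For each $W$ choose two cells that realize $\mathfrak d(W)$. Then choose a shortest sequence $V_1,\dots,V_n$ of islands and joints such that $V_1$ and $V_n$ meet these two cells and consecutive terms intersect. Its terms are distinct, and no two islands are consecutive. All the cells that meet a given joint contain its label, so they touch. Choosing a cell that meets $V_t\cap V_{t+1}$ for each $t$, we see that $\mathfrak d(W)\le n$.

If $i\in\cA$ is not crowded, its \emph{clump} is the set of points of $\cA$ within distance $2R$ of $i$. It lies within $\rho'/2$ of $i$, so it has $O(L^2)$ elements and is at distance more than $R$ from the rest of $\cA$. Two clumps are equal or disjoint. Call an island $V_t$ a \emph{link} if $V_{t-1}$ and $V_{t+1}$ are joints whose labels are not crowded and have different clumps.

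Consider two successive joints of the sequence. Either one of them has a crowded label, or their labels have the same clump, or there is a link between them. Each clump carries $O(L^2)$ joints. Therefore
\begin{equation}\label{eq:count}
\mathfrak d(W)\ll L^2\big(1+\#\{\text{joints with a crowded label}\}+\#\{\text{links}\}\big),
\end{equation}
where we count along the sequence chosen for $W$.

Say that a link has \emph{class} $q$ if the number of cells it meets lies in $[2^q,2^{q+1})$. There are $O(L)$ classes. A link is \emph{inner} if at least $4C_0$ links of its class precede it and at least $4C_0$ follow it. Each sequence has $O(L)$ links that are not inner.

Let $Z_q$ be the union of a random family of cells, each chosen independently with probability $2^{-q-1}$. Let $U=V_t$ be an inner link of class $q$. Since a cell meets at most $C_0$ clusters, the links preceding $U$ meet at least $2^{q+2}$ cells. At least $2^{q+1}$ of these cells do not meet $U$. The same holds for the links following $U$. So with probability at least $\frac14(1-2e^{-1})$,
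\begin{equation}\label{eq:ghost}
Z_q\text{ avoids }U\text{ and meets islands }V_{t'},V_{t''}\text{ with }t'<t<t''.
\end{equation}

Let $c$ be the clump of the label of $V_{t-1}$. We claim that if \eqref{eq:ghost} holds, then $c$ meets the core $\cC_1(Z_q)$ defined with $Z=Z_q$. Put $v=a_c$ and $w=a_{\cA\setminus c}$. Joints with a label in $c$ lie in $\{G+v>0\}$, and the other joints lie in $\{G+w>0\}$. Joints of these two types are disjoint, so all the joints between two successive islands have the same type.

The indicator $1_U$ belongs to $\cL(G)$. Suppose that $1_U=\alpha-\beta$ with $\alpha\in\cL(G+v)$ and $\beta\in\cL(G+w)$, and follow $\alpha$ along the islands from $V_{t'}$ to $V_{t''}$. Across joints of the first type $\alpha$ does not change. Across joints of the second type $\beta$ does not change, so $\alpha$ changes as $1_U$ does. We enter $U$ through the first type and leave it through the second, so the total change of $\alpha$ is $-1$. But $\alpha$ vanishes on $V_{t'}$ and on $V_{t''}$, which is a contradiction. By Lemma \ref{lem:top}(c) we get $\Delta(G;v,w)\ge1$. By additivity some index of $c$ interacts in $\cB_1$ with some index of $\cA\setminus c$, and the claim follows.

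Each clump arises in this way from $O(L^2)$ links, counting over all $W$. So the total number of inner links of class $q$ is $O(L^2\,\E_{Z_q}|\cC_1(Z_q)|)$. By \eqref{eq:count},
\[
\mathcal X(F,a)\lesssim\#\{\text{crowded indices}\}+\sum_q\E_{Z_q}|\cC_1(Z_q)| .
\]
The sets $Z_q$ are independent of $g$, so Lemma \ref{lem:crowded} and Proposition \ref{prop:core} complete the proof.
\end{proof}

\section{The number of long level curves}\label{sec:cross}

\subsection{Crossings of a square}\label{sec:squares}

Let $X_r$ be the number of components of $\{f>u\}\cap\square_r$ that meet both the left and the right side of $\square_r$.

\begin{proposition}\label{prop:square}
Uniformly in $1\le r\le\ell/100$, we have $\E[X_r^2]\lesssim\ell^{18\eta}r$.
\end{proposition}

\begin{proof}
On a great circle $f$ is a trigonometric polynomial of degree at most $\ell$, so $X_r\le2\ell+1$. It is therefore enough to show that for every $m\ge1$
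\begin{equation}\label{eq:tail}
\PP(X_r\ge m)\lesssim\ell^{18\eta}r\,m^{-2}+\ell^{-10}.
\end{equation}
Put $J=\lceil1/\eta\rceil$. We may assume that $m\ge4C_0L^{4J}$ and that $\PP(X_r\ge m)\ge2\ell^{-10}$.

\emph{Passing to the interpolant.} Let $\delta=\ell^{-50}$ and $F=\cS f-u-\delta$. By \eqref{eq:interp} and Lemma \ref{lem:A2}, two things hold outside an event of probability $\ell^{-40}$. First, in $\square_r$,
\[
\{f>u+2\delta\}\subset\{F>0\}\subset\{f>u\}.
\]
Second, $f$ has no critical value in $[u,u+2\delta]$ on the square, on its sides or at its corners. Then each crossing component of $\{f>u\}$ contains one of $\{f>u+2\delta\}$. So $F$ has at least $X_r$ clusters that cross horizontally.

The same applies to vertical crossings, whose number has the law of $X_r$. Let $\mathcal V$ be the set of $h\in\cH$ such that $\cS h-u-\delta$ has at least $m$ clusters that cross vertically. Then $\PP(f\in\mathcal V)>\ell^{-10}$.

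\emph{Moving the field into $\mathcal V$.} Write $f=\sum_{j=0}^J\sigma_jg_j$, where the $g_j$ are independent copies of $f$, $\sigma_j=\sigma_0\ell^{-j\eta}$ and $\sum_j\sigma_j^2=1$. We construct $v_0,\dots,v_J\in\cH$ of norm at most $L$, with $v_j$ a function of $g_0,\dots,g_j$, such that outside an event of negligible probability
\begin{equation}\label{eq:transport}
f+\sum_{j=0}^J\sigma_jv_j\in\mathcal V .
\end{equation}
Put $p_j(h)=\PP(h+\sum_{i>j}\sigma_ig_i\in\mathcal V)$ and $h_j=\sum_{i\le j}\sigma_i(g_i+v_i)$. Suppose that $p_{j-1}(h_{j-1})>p:=2^{-j}\ell^{-10}$, which is true for $j=0$. Then the set
\[
\Gamma=\{g\in\cH:p_j(h_{j-1}+\sigma_jg)>p/2\}
\]
has Gaussian measure at least $p/2$. By Gaussian concentration, $g_j$ is at distance less than $L$ from $\Gamma$, except with negligible probability.

For $j<J$ the set $\Gamma$ is open. We let $v_j$ be the first term of a fixed dense sequence in the ball of radius $L$ for which $g_j+v_j\in\Gamma$, and we put $v_j=0$ if there is none. For $j=J$ we need only the existence of $v_J$. Since $p_J$ is the indicator of $\mathcal V$, this gives \eqref{eq:transport}.

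\emph{The profiles.} For $0\le j<J$ define
\[
a^{(j)}_i=\sigma_j\Big(r^{-1/2}+\max_{i'\in I}|(\cS v_j)_{i'}|\,(1+|i-i'|)^{-1/2+\eta}\Big).
\]
This satisfies \eqref{eq:profile} by the triangle inequality. For $v\in\cH$ and $1\le s\le8r$, the two inequalities in \eqref{eq:local} give
\[
\int_{\square_r}\sup_{B(y,s)}v^2\,dy\ll\frac1s\int_{\square_r}\int_{B(y,2s)}v(x)^2\,dx\,dy\ll s\int_{B(o,20r)}v^2\ll sr\|v\|^2 .
\]
Splitting the maximum according to the dyadic size $s$ of $1+|i-i'|$, we get
\begin{equation}\label{eq:energy}
\sum_i\big(a_i^{(j)}\big)^2\ll\sigma_j^2\rho^{-2}\Big(r+\sum_ss^{-1+2\eta}\,srL^2\Big)\lesssim\ell^{8\eta}r\,\sigma_{j+1}^2 .
\end{equation}

Let $F^{(0)}=F$ and $F^{(j+1)}=F^{(j)}-a^{(j)}$, and put $\mathcal X_j=\mathcal X(F^{(j)},a^{(j)})$. Condition on all the $g_i$ except $g_{j+1}$. Then $a^{(0)},\dots,a^{(j)}$ are fixed, and $F^{(j)}$ has the form \eqref{eq:setting} with $\sigma=\sigma_{j+1}$. Proposition \ref{prop:chain} and \eqref{eq:energy} give
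\begin{equation}\label{eq:Xj}
\E\,\mathcal X_j\lesssim\ell^{18\eta}r .
\end{equation}
Finally let $G=F+\sum_{j=0}^J\sigma_j\cS v_j$. The coordinates of $\sigma_J\cS v_J$ are $O(\sigma_0L/\ell)$, which is less than $\sigma_0r^{-1/2}$. Hence $F^{(J)}\le G$.

\emph{Counting the cuts.} Suppose that \eqref{eq:transport} holds and that $F$ has $m$ clusters $W_1,\dots,W_m$ that cross horizontally. For $W$ among these, let $n_j(W)$ be the length of a shortest $F^{(j)}$-chain in $W$ from a cell on the left side to a cell on the right side. Thus $n_0(W)=1$.

A shortest chain uses each cluster $U$ of $F^{(j)}$ at most once. We can replace the step through $U$ by an $F^{(j+1)}$-chain in $U$ of length at most $\mathfrak d(U)$. The $W_t$ are disjoint, so
\[
\sum_tn_{j+1}(W_t)\le L^4\sum_tn_j(W_t)+\mathcal X_j ,
\]
and therefore
\[
\sum_tn_J(W_t)\le L^{4J}\Big(m+\sum_{j<J}\mathcal X_j\Big).
\]

On the other hand, the cells and clusters of an $F^{(J)}$-chain from left to right form a path-connected set. This set meets each of the $m$ vertically crossing clusters $V$ of $G$. If a cluster of the chain meets $V$, then it is contained in $V$, because $F^{(J)}\le G$. So in every case a cell of the chain meets $V$. A cell meets at most $C_0$ clusters of $G$, and hence $m\le C_0(n_J(W_t)+1)\le2C_0n_J(W_t)$.

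Summing over $t$ and using $m\ge4C_0L^{4J}$, we obtain
\[
m^2\le4C_0L^{4J}\sum_{j<J}\mathcal X_j .
\]
Markov's inequality and \eqref{eq:Xj} now give \eqref{eq:tail}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:long}}

A long curve need not cross many squares of comparable size. If it does not, it splits into two large pieces. We say that an arc \emph{crosses} a rotated square $\mathsf g\square_s$, with $\mathsf g\in SO(3)$, if it has a subarc in the square that joins the left side to the right side. Haar measure is denoted by $d\mathsf g$.

\begin{lemma}\label{lem:arc}
There are absolute constants $c>0$ and $0<c_0<1/100$ such that every simple arc $\gamma$ of diameter $b\le c_0\ell$ has one of the following properties:
\begin{enumerate}[(i)]
\item for each $s\in[0.485b,0.49b]$, the set of $\mathsf g$ for which $\gamma$ crosses $\mathsf g\square_s$ has Haar measure at least $cb^2/\ell^2$;
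\item $\gamma$ contains two subarcs with disjoint interiors and with diameters $12b/13$ and $5b/13$.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing to a subarc, we may assume that the endpoints $p,q$ are at distance $b$. Use the gnomonic chart centred at their midpoint, with $p$ and $q$ on the horizontal axis. If $c_0$ is small, this chart distorts distances on $\gamma$ by a factor of at most $1.001$.

Suppose that the heights of the points of $\gamma$ fill an interval of length at least $0.95b$. Let $p',q'$ be points of extreme height, named so that $p,p',q',q$ occur in this order. The subarc from $p'$ to $q'$ has diameter at least $0.94b$. One of $p',q'$ has height at least $0.475b$ in absolute value, so one of the two remaining subarcs has diameter at least $0.47b$. Trimming these subarcs gives (ii).

Otherwise all the heights lie within $0.475b$ of some $y_0$. Then $\gamma$ crosses the Euclidean square with centre $(0,y_0)$ and half-side $s$, with a margin of $0.01b$ at all four sides. For small $c_0$ it therefore crosses $\mathsf g\square_s$ whenever the centre of that square is within $b/1000$ of $(0,y_0)$ and its axis is within an angle $1/1000$ of the horizontal. This gives (i).
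\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:long}]
We may assume that $r\le c_0\ell$, since a larger cap is covered by $O(1)$ caps of radius $c_0\ell$. Almost surely $\{f=u\}$ consists of smooth closed curves. Each curve counted by $M_r$ contains an arc of diameter exactly $r$ inside $B(o,2r)$.

Split these arcs repeatedly as in Lemma \ref{lem:arc}(ii). Stop at an arc when it has property (i) or has diameter less than $3$. Since $12^2+5^2=13^2$, the squares of the diameters of the final arcs add up to $r^2M_r$. The arcs of diameter less than $3$ contribute at most $3\mathfrak L$ to this sum, where $\mathfrak L$ is the length of $\{f=u\}\cap B(o,2r)$.

Let $Y(\mathsf g,s)$ be the number of components of $\{f=u\}\cap\mathsf g\square_s$ that join the left and right sides. For almost all $(\mathsf g,s)$ the level set is transversal to the boundary of the square. Then distinct final arcs that cross the square give distinct components. Property (i) yields
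\[
r^2M_r\ll\mathfrak L+\ell^2\int_1^r\int_{\{\mathsf go\in B(o,3r)\}}Y(\mathsf g,s)\,d\mathsf g\,\frac{ds}{s}.
\]

Each arc counted by $Y(\mathsf g,s)$ borders a crossing component of $\{f>u\}\cap\mathsf g\square_s$. Three such arcs cannot border the same component, because the middle one separates the other two. Thus $\|Y(\mathsf g,s)\|_2\le2\|X_s\|_2$. Also $\|\mathfrak L\|_2\ll r^2$ by Lemma \ref{lem:A2}. Minkowski's inequality and Proposition \ref{prop:square} give
\[
\|M_r\|_2\ll1+\int_1^r\|X_s\|_2\,\frac{ds}s\lesssim\ell^{9\eta}\sqrt r .
\]
Since $\eta$ is arbitrary, the theorem follows.
\end{proof}

\section{The variance of the number of level curves}\label{sec:variance}

\subsection{Decorrelation of the higher chaoses}

Let $y_m=(4\pi/(2\ell+1))^{1/2}Y_{\ell m}$, $|m|\le\ell$, be the usual orthonormal basis of the complexification of $\cH$. Let $\Pi_n$ be the projection onto the span of the $y_m$ with $|m|\le n$. For a square integrable functional $\Psi$ of $f$, we write $\Psi^{\ge4}$ for its projection onto the Wiener chaoses of order at least four.

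\begin{lemma}\label{lem:decor}
Let $n\ge1$, and let $\Psi$ be a square integrable function of $\Pi_nf$ that is invariant under the rotations fixing $o$. Put $\Psi_x=\Psi(f\circ\mathsf g)$, where $\mathsf go=x$. Then
\[
\Big\|\int_{\mathbb S^2}\Psi_x^{\ge4}\,dx\Big\|_2^2\ll\ell^2n^3L\,\|\Psi\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $x=\mathsf go$ have polar angle $\vartheta$, and put $s=\ell\sin\vartheta$. The component of $\Psi$ in the $q$-th chaos has a symmetric kernel $t\in(\Pi_n\cH)^{\otimes q}$ and variance $q!\|t\|^2$. Its covariance with the same component of $\Psi_x$ is $q!\langle t,T^{\otimes q}t\rangle$, where $T$ is the compression to $\Pi_n\cH$ of the action of $\mathsf g$.

We have $\|T\|\le1$, and the entries of $T$ have modulus $|d^\ell_{mm'}(\vartheta)|$, where $d^\ell$ is Wigner's matrix. If $s\ge8n$, then Lemma \ref{lem:A3} gives
\[
\|Ty_m\|^2\ll n/s,\qquad\|T^*y_m\|^2\ll n/s,\qquad\|T\|^2\ll n^2/s .
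\]
Write $t=\sum_my_m\otimes t_m$. Since $t$ is invariant under the rotations fixing $o$, the $t_m$ transform by distinct characters, and so they are orthogonal. Let $T_j$ denote $T$ acting on the $j$-th factor. Then
\[
\|T_1t\|^2=\sum_m\|Ty_m\|^2\|t_m\|^2\ll\frac ns\|t\|^2,
\]
and the same bound holds for $T_2^*t$. For $q\ge4$ it follows that
\[
|\langle t,T^{\otimes q}t\rangle|=|\langle T_2^*t,\,T_3\cdots T_q\,T_1t\rangle|\ll\|T\|^2\,\frac ns\,\|t\|^2\ll\frac{n^3}{s^2}\|t\|^2 ,
\]
with a constant independent of $q$. The last bound is trivial when $s<8n$.

Summing over $q\ge4$ gives $|\E[\Psi_o^{\ge4}\Psi_x^{\ge4}]|\ll\min(1,n^3s^{-2})\|\Psi\|_2^2$. The sphere has area $4\pi\ell^2$, and
\[
\ell^4\int_0^\pi\min\Big(1,\frac{n^3}{\ell^2\sin^2\vartheta}\Big)\sin\vartheta\,d\vartheta\ll\ell^2n^3L .\qedhere
\]
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:reduction}}

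Let $r$ run over $L^2,2L^2,4L^2,\dots$, up to the first value that exceeds $\pi\ell$. Let $(\psi_r)$ be the piecewise linear partition of unity with these nodes, with $\psi_{L^2}=1$ on $[0,L^2]$. For $h\in\cH$ and $x\in\mathbb S^2$ put
\[
\Psi_{r,x}(h)=\sum_\gamma\psi_r(\diam\gamma)\,\frac{(r-d(x,\gamma))_+}{\int_{\mathbb S^2}(r-d(y,\gamma))_+\,dy},
\]
where $\gamma$ runs over the components of $\{h=u\}$. There are $O(\ell^3)$ of these, by Milnor's bound \cite{Mi}. Then
\begin{equation}\label{eq:decomp}
N_\ell(u)=\sum_r\int_{\mathbb S^2}\Psi_{r,x}(f)\,dx .
\end{equation}
Only components that meet $B(x,r)$ and lie in $B(x,3r)$ contribute to $\Psi_{r,x}$. For these the denominator is of order $r^3$. So each summand is $O(r^{-2})$, and it is $O(1)$-Lipschitz in $\gamma$ for the Hausdorff distance.

Let $\Omega$ be the event that $\|f\|\le\ell$, that $\|f\|_\infty\le L$, and that $|f-u|+|\nabla f|\ge\ell^{-40}$ everywhere. By Lemmas \ref{lem:A1} and \ref{lem:A2}, $\PP(\Omega^c)\ll\ell^{-37}$. We first claim that
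\begin{equation}\label{eq:Psinorm}
\|\Psi_{r,o}(f)\|_2^2\ll\ell^\eps r^{-3}.
\end{equation}
For $r>L^2$ this follows from Theorem \ref{thm:long}, after covering $B(o,r)$ by $O(1)$ caps of radius $r/2$.

For $r=L^2$ we work on $\Omega$ and use the interpolant on $\square_{4r}$. Each level curve in $B(o,3r)$ is the outer boundary of its own component of $\{f\ne u\}$. This component contains a critical point of $f$, at which $|f-u|\ge\ell^{-40}$. By \eqref{eq:interp} it therefore contains a cluster of one of the two functions $\pm(\cS f-u)-\ell^{-50}$. By Lemma \ref{lem:top}(a) there are $O(L^4\ell^{4\eta})$ such clusters. This gives \eqref{eq:Psinorm} when $\eta$ is small.

Next let $n=\min(\ell,\lceil100r\rceil)$ and $\tilde\Psi(f)=\Psi_{r,o}(\Pi_nf)$. We claim that
\begin{equation}\label{eq:Psiapprox}
\|\Psi_{r,o}-\tilde\Psi\|_2\ll\ell^{-10}.
\end{equation}
We may assume that $n<\ell$. By Lemma \ref{lem:A3}, $|y_m|\le2^{-|m|}$ on $B(o,10r)$ for $|m|>n\ge100L^2$. On $\Omega$ the function $f-\Pi_nf$ is thus negligible on $B(o,10r)$, and its $C^2$ norm is $O(\ell)$. So its $C^1$ norm on $B(o,9r)$ is at most $\ell^{-100}$.

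Along the segment from $f$ to $\Pi_nf$, the gradient on the level set in this cap is at least $\ell^{-40}/2$. The level curves therefore move by an isotopy with speed at most $2\ell^{-60}$. Hence $|\Psi_{r,o}-\tilde\Psi|\ll\ell^{-57}$ on $\Omega$. Both functionals are always $O(\ell^3)$, and \eqref{eq:Psiapprox} follows.

The functional $\tilde\Psi$ satisfies the hypotheses of Lemma \ref{lem:decor}. By \eqref{eq:Psinorm} and \eqref{eq:Psiapprox},
\[
\Big\|\int_{\mathbb S^2}\Psi_{r,x}^{\ge4}\,dx\Big\|_2^2\ll\ell^2r^3L\cdot\ell^\eps r^{-3}=\ell^{2+\eps}L .
\]
There are $O(L)$ values of $r$ in \eqref{eq:decomp}, and $\eps$ is arbitrary. Therefore
\begin{equation}\label{eq:high}
\|N_\ell(u)^{\ge4}\|_2^2\ll\ell^{2+\eps}.
\end{equation}

It remains to identify the first three chaoses. Since $N_\ell(u)$ is invariant under rotations, its kernels are invariant symmetric tensors. By the Clebsch--Gordan decomposition, the invariants in $\cH$, $\cH^{\otimes2}$ and $\cH^{\otimes3}$ have dimensions $0$, $1$ and $1$. The last space is spanned by the $3j$ symbol, which is symmetric for even $\ell$ and antisymmetric for odd $\ell$ \cite[Chapter 8]{VMK}. For even $\ell$ the variable $h_{\ell;3}$ is not zero \cite[Lemma 3.1]{MW}. So the first chaos of $N_\ell(u)$ vanishes, and the next two are $\alpha_\ell(u)h_{\ell;2}$ and $\beta_\ell(u)h_{\ell;3}$ for suitable constants.

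Now let $u=0$. The count $N_\ell(0)$ is an even function of $f$, so its third chaos vanishes. It depends only on $f/\|f\|$, so it is independent of $h_{\ell;2}$, which is a function of $\|f\|$. Thus its second chaos vanishes too. Together with \eqref{eq:high} this proves Theorem \ref{thm:reduction}. Theorem \ref{thm:main} follows, since $\mathcal N_\ell=N_\ell(0)+1$ almost surely. \qed

\section{Appendix}

We collect here the facts about spherical harmonics that were used above. As before, they are stated in the rescaled metric $d$.

\begin{lemma}\label{lem:A1}
For $d(x,y)\le\ell$ we have
\[
|K(x,y)|\ll(1+d(x,y))^{-1/2},\qquad1-K(x,y)^2\gg\min(1,d(x,y)^2).
\]
Every $h\in\cH$ satisfies $\|h\|_{C^j}\ll_j\|h\|_\infty\le\|h\|$ and
\begin{equation}\label{eq:local}
s\,h(x)^2\ll\int_{B(x,s)}h^2\ll s\|h\|^2\qquad(1\le s\le\ell).
\end{equation}
The probability that $\|f\|_\infty>L$ or $\|f\|>\ell$ is negligible.
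\end{lemma}

\begin{proof}
The bounds on $K$ follow from Hilb's formula \cite[(8.21.17)]{Sz} and the Taylor expansion of $P_\ell$ at $1$. The bound on derivatives is Bernstein's inequality, and $|h(x)|=|\langle h,K(x,\cdot)\rangle|\le\|h\|$.

The second inequality in \eqref{eq:local} is \cite[(4.1)]{So}. That estimate states that an $L^2$-normalized eigenfunction on the unit sphere has mass $O(t)$ in any cap of angular radius $t\ge1/\ell$. For the first inequality, note that the average of $h$ over the rotations fixing $x$ is $h(x)K(x,\cdot)$. Hence $\int_{B(x,s)}h^2\ge h(x)^2\int_{B(x,s)}K(x,\cdot)^2$, and the last integral is $\gg s$ by Hilb's formula.

By Bernstein's inequality, $\|f\|_\infty$ is at most twice the maximum of $|f|$ over a net of $O(\ell^2)$ points. A union bound gives the claim on $\|f\|_\infty$. Finally, $\|f\|^2$ is a chi-square variable with $2\ell+1$ degrees of freedom.
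\end{proof}

\begin{lemma}\label{lem:A2}
Let $0<\delta<1$. Up to a negligible term, the probability that $|f-u|+|\nabla f|\le\delta$ somewhere on the sphere is $O(\ell^3\delta)$. The same holds on a fixed great circle with the tangential derivative, and at a fixed point without the derivative. The length of $\{f=u\}\cap B(o,1)$ has second moment $O(1)$.
\end{lemma}

\begin{proof}
If such a point exists and $\|f\|_\infty\le L$, then $|f-u|+|\nabla f|\ll L\delta$ at a point of a $\delta$-net. The net has $O(\ell^2\delta^{-2})$ points, and at each of them this has probability $O(L^3\delta^3)$. The other two cases are proved in the same way.

For the length we use the Kac--Rice formula. For $x,y\in B(o,1)$, the density of $(f(x),f(y))$ is $O(1/d(x,y))$, which is integrable. Given $f(x)=f(y)=u$, the mean of $f$ is $u(K(x,\cdot)+K(y,\cdot))/(1+K(x,y))$, whose gradient is bounded. The conditional variance of $\nabla f$ is also bounded.
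\end{proof}

\begin{lemma}\label{lem:A3}
We have $|y_m(x)|\le d(o,x)^{|m|}/|m|!$. If $|m|,|m'|\le n$ and $\ell\sin\vartheta\ge8n\ge8$, then
\[
|d^\ell_{mm'}(\vartheta)|^2\ll\frac1{\ell\sin\vartheta}.
\]
\end{lemma}

\begin{proof}
For $m\ge0$, at polar angle $\vartheta$,
\[
|y_m|=\Big(\frac{(\ell-m)!}{(\ell+m)!}\Big)^{1/2}\sin^m\vartheta\,\big|P_\ell^{(m)}(\cos\vartheta)\big| .
\]
The first bound follows from
\[
|P_\ell^{(m)}|\le P_\ell^{(m)}(1)=\frac{(\ell+m)!}{2^mm!\,(\ell-m)!},\qquad\frac{(\ell+m)!}{(\ell-m)!}\le(2\ell)^{2m}.
\]

By \cite[Chapter 4]{VMK}, the function $v=\sqrt{\sin\vartheta}\,d^\ell_{mm'}(\vartheta)$ satisfies $\int_0^\pi v^2=2/(2\ell+1)$ and $v''+Vv=0$, where
\[
V=\Big(\ell+\frac12\Big)^2-\frac{m^2+m'^2-2mm'\cos\vartheta-\frac14}{\sin^2\vartheta}.
\]
Consider the interval on which $\ell\sin\vartheta\ge4n$. It contains $[\pi/6,5\pi/6]$. On this interval $V$ is of order $\ell^2$, and $\int|V'|\ll\int n^2\sin^{-3}\vartheta\,d\vartheta\ll\ell^2$. The energy $\mathcal E=v^2+v'^2/V$ satisfies $|\mathcal E'|\le\mathcal E|V'|/V$, so it varies by at most a bounded factor there.

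Multiplying the equation by $v$ and a cutoff, and integrating by parts, gives $\int_{\pi/3}^{2\pi/3}v'^2\ll\ell^2\int_0^\pi v^2$. Hence $v^2\le\mathcal E\ll1/\ell$ on the whole interval.
\end{proof}

\end{document}
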